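# Monopole Floer theory without irreducibles, and the Sasahira–Stoffregen conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed oriented Riemannian three-manifold with a torsion spin$^c$ structure, we construct a perturbation of the Chern–Simons–Dirac functional with no irreducible critical points and no irreducible trajectories. Monopole Floer homology is therefore determined by a finite-dimensional family of linear Dirac operators. We use this to prove the conjecture of Sasahira and Stoffregen that their Floer spectrum for $b_1>0$ recovers monopole Floer homology. We also give a semialgebraic model for Manolescu's spectrum, and a topological bound on harmonic spinors for spectrally large metrics.

## 1. Introduction

Throughout, $Y$ is a closed, connected, oriented Riemannian three-manifold and $\mathfrak s$ is a torsion spin$^c$ structure. Coefficients are integral unless stated otherwise.

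### Previous results

Kronheimer and Mrowka [KM] define monopole Floer homology by counting trajectories. For $b_1=0$, Manolescu [Ma] defines a Floer spectrum by finite-dimensional approximation, and the monograph of Lidman and Manolescu [LM] proves that the two theories agree. Sasahira and Stoffregen [SS] extend the spectrum to all $Y$ with vanishing triple cup product on $H^1(Y;\mathbb Z)$. This condition is necessary for the polarization to be trivial, and is automatic when $b_1\le2$. They conjecture that their spectrum $\mathbf{SWF}^u$ recovers monopole Floer homology [SS, §1.2]. To my knowledge, this has remained open for $b_1>0$.

In another direction, Lin [Lin] studies *spectrally large* metrics, those with $\lambda_1^*>-\frac12\inf\tilde s$. Here $\lambda_1^*$ is the least Laplace eigenvalue on coexact 1-forms, and $\tilde s$ is the sum of the two least Ricci eigenvalues. When the locus of flat connections with harmonic spinors is smooth, he finds regular perturbations without irreducible critical points. Irreducible trajectories remain uncontrolled, and he computes the rational Floer homology when the spectral flow is at most one. Lin and Lipnowski [LL2] treat hyperbolic examples with $b_1=1$. Other special families without irreducibles are listed in [LME].

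### New results

**Theorem A.** *Suppose the triple cup product of $Y$ vanishes. Then there are isomorphisms of relatively graded $\mathbb Z[U]$-modules*
$$\tilde H^{S^1}_*(\mathbf{SWF}^u)\cong\widecheck{HM}_*(Y,\mathfrak s),\qquad c\tilde H^{S^1}_*(\mathbf{SWF}^u)\cong\widehat{HM}_*(Y,\mathfrak s),\qquad t\tilde H^{S^1}_*(\mathbf{SWF}^u)\cong\overline{HM}_*(Y,\mathfrak s),$$
*and an isomorphism of relatively graded groups $\tilde H_*(\mathbf{SWF}^u)\cong\widetilde{HM}_*(Y,\mathfrak s)$.*

The left sides are Borel, coBorel, Tate and ordinary homology, and $\widetilde{HM}$ is the homology of the cone of $U$. These are the four isomorphisms conjectured in [SS]. Absolute gradings are left imprecise there, and we do not normalize them. For $b_1=0$ we obtain a new proof of the Lidman–Manolescu isomorphisms.

The main tool applies to every $Y$. Let $\mathbb T$ be the torus of flat spin$^c$ connections. Let $V=V_+\oplus V_-$ be a finite sum of eigenspaces of $*d$ on coexact 1-forms, split by sign. The manifold $M=\mathbb T\times V$ parametrizes Dirac operators $D_x$. In §2 we define when $V$ is *sufficient*. Every $V$ containing the eigenforms below an explicit threshold is sufficient, and $V=0$ is sufficient for spectrally large metrics.

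**Theorem B.** *Let $V$ be sufficient. There is an admissible perturbation with no irreducible critical points, no irreducible trajectories between critical points, and no trajectories from boundary-unstable to boundary-stable critical points.*

*For this perturbation, $\bar C$ is the coupled Morse complex of a function on $M$ and a small perturbation of the linear family $D_x$. The unstable generators span a subcomplex $C^u$, and*
$$\hat C=C^u,\qquad \check C=\bar C/C^u,$$
*up to the usual signs and degree shift. This holds with any local coefficients.*

For large $R$, put
$$P=\{x\in M:\|v_+\|\le R,\ \|v_-\|\le R\},\qquad P_-=\{x\in P:\|v_-\|=R\},$$
where $v_\pm$ are the components of $x$ in $V_\pm$.

**Theorem C.** *Suppose $b_1=0$ and $V$ is sufficient. Take $R$ large, then $\ell$ large. Let $E$ be the span of the eigenspinors of $D_0$ with eigenvalues in $[-\ell,\ell]$, and set*
$$\tilde Z=\{(v,\psi)\in P\times E:\ \|\psi\|=1,\ \langle D_v\psi,\psi\rangle\le0\}.$$
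*Then $SWF(Y,\mathfrak s)$ is a formal desuspension of the mapping cone of the projection*
$$\tilde Z/\tilde Z|_{P_-}\longrightarrow P/P_-.$$
*The equivalence is $S^1$-equivariant, and $\mathrm{Pin}(2)$-equivariant if $\mathfrak s$ is spin.*

There is no spectral flow around loops in $M$, so the ordered eigenvalues of $D_x$ define continuous functions $\lambda_j(x)$, $j\in\mathbb Z$. Put $M_j=\{x\in P:\lambda_j(x)\le0\}$. Let $d(Y,\mathfrak s)$ be the least absolute grading in which $\overline{HM}\to\widecheck{HM}$ is nonzero with coefficients in $\mathbb Q[H^1(Y;\mathbb Z)]$.

**Theorem D.** *Let $V$ be sufficient and $R$ large.*

1. *Up to an overall shift, there is a spectral sequence*
$$E^1=\bigoplus_j H_{*-2j}(M_j,M_j\cap P_-)\ \Longrightarrow\ \widehat{HM}_*(Y,\mathfrak s).$$
*If $b_1+\dim V\le2$, then $\widehat{HM}_*\cong E^1$ as graded groups.*

2. *If $V=0$ is sufficient, then every $b\in\mathbb T$ satisfies*
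$$\dim_{\mathbb C}\ker D_b\le b_1+\tfrac12\big(d(Y,\mathfrak s)+d(-Y,\mathfrak s)\big).$$

### The idea

At an irreducible solution, the gradient of the Chern–Simons functional points in a direction in which a zero Dirac eigenvalue decreases. On finitely many modes, we replace Chern–Simons by a small function whose gradient increases every zero eigenvalue. This perturbation is large but tame, so it changes neither Floer theory. Both theories then reduce to the same linear problem.

Functions transverse to the kernel locus come from [Lin] and [KM, §37]. The new points are the enlargement of $\mathbb T$ to $M$, the construction of such functions for arbitrary kernel loci, and the exclusion of trajectories.

## 2. Sufficient subspaces

Fix a spin$^c$ connection $B_0$ with flat determinant. For a real 1-form $a$, let $\nabla^a$ and $D_a=D_0+i\rho(a)$ be the covariant derivative and Dirac operator of $B_0+ia$. Inner products are real, and $\|\cdot\|$ is the $L^2$ norm. Define a 1-form $\mu(\psi)$ by
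$$2\langle\mu(\psi),a\rangle=\langle i\rho(a)\psi,\psi\rangle .$$
Then $|\mu(\psi)|=\frac12|\psi|^2$, and $\mu(\psi)$ is coclosed when $\psi$ is an eigenspinor. The Chern–Simons–Dirac functional is $\frac12\langle a,*da\rangle+\frac12\langle D_a\Psi,\Psi\rangle$. With $s$ the scalar curvature, the Weitzenböck formula reads, pointwise,
$$\langle D_a^2\psi,\psi\rangle=\langle(\nabla^a)^*\nabla^a\psi,\psi\rangle+\tfrac s4|\psi|^2-2\langle *da,\mu(\psi)\rangle.\tag{2.1}$$

Split the coclosed forms orthogonally as $\mathcal H^1\oplus V\oplus W$, with $\mathcal H^1$ the harmonic forms. Write $b,v,w$ for the components of $a$, and $x=([b],v)\in M$. Dividing by based harmonic gauge transformations gives a Hilbert bundle of spinors $\mathcal E\to M$, with a flat connection $\nabla$ and operators $D_x=D_{b+v}$.

Let $\nu(\psi)$ be the projection of $\mu(\psi)$ to $T_xM=\mathcal H^1\oplus V$. Then $\|\nu(\psi)\|\le C\|\psi\|^2$, and
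$$\langle(\nabla_XD)\psi,\psi\rangle=2\langle X,\nu(\psi)\rangle\qquad(X\in T_xM).\tag{2.2}$$

**Definition 2.1.** The space $V$ is *sufficient* if there are no $x\in M$, $w\in W$, $r\ge0$ and unit spinor $\psi$ with
$$D_{x+w}\psi=0,\qquad *dw+r^2\mu(\psi)=0,\qquad\nu(\psi)=0.\tag{2.3}$$

Put $\kappa=\max(0,-\frac14\min s)$. Let $C_S$ be a constant such that $\|u\|_6\le\|u\|_2+C_S\|du\|_2$ for all functions $u$, using the volume measure normalized to have mass one.

**Proposition 2.2.**

(a) *$V$ is sufficient if it contains all coexact eigenforms with Laplace eigenvalue at most $8\kappa(1+C_S\sqrt\kappa)^2$.*

(b) *$V=0$ is sufficient if the metric is spectrally large.*

*Proof.* Suppose (2.3) holds, and put $a=b+v+w$. Then $\mu=\mu(\psi)$ is a nonzero element of $W$.

(a) Use the normalized measure, put $u=|\psi|$, and rescale so that $\|u\|_2=1$. Integrating (2.1) gives $\|\nabla^a\psi\|_2^2\le\kappa$.

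Set $\eta=2\mu/u$. Fibrewise, $\psi\mapsto\eta$ is the cone on the Hopf map, which is 2-Lipschitz. Hence $\|d\eta\|_2^2\le8\kappa$. Let $\lambda$ be the least Laplace eigenvalue on $W$. Then
$$\|u\|_3^3=\langle2\mu,\eta\rangle=\langle(*d)^{-1}2\mu,*d\eta\rangle\le\|u\|_4^2\sqrt{8\kappa/\lambda}\le\|u\|_3\|u\|_6\sqrt{8\kappa/\lambda}.$$
We have $\|u\|_3\ge1$, and Kato's inequality gives $\|u\|_6\le1+C_S\sqrt\kappa$. So $\lambda\le8\kappa(1+C_S\sqrt\kappa)^2$, a contradiction.

(b) This is the argument of [LL1]. Harmonic spinors satisfy $|\nabla\mu|^2+|d\mu|^2=|\psi|^2|\nabla^a\psi|^2$, with $\nabla\mu$ the Levi-Civita derivative. This is [LL1, Proposition 1], whose proof uses only the Dirac equation.

Multiply (2.1) by $|\psi|^2$ and integrate, using $*da=-r^2\mu$. We obtain
$$\|\nabla\mu\|^2+\|d\mu\|^2+\int s|\mu|^2\le0.$$
Bochner's formula now gives $2\|d\mu\|^2\le-(\inf\tilde s)\|\mu\|^2$. Since $\mu$ is coexact, this contradicts spectral largeness. ∎

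**Lemma 2.3.** *For any $V$, the set of $(\delta,x,w,r,\psi)$ with $|\delta|\le1$, $r\ge0$, $\|\psi\|=1$ and*
$$D_{x+w}\psi=\delta\psi,\qquad *dw+r^2(\mu-\nu)=0,\qquad\langle *dv,\nu\rangle+r^2\|\nu\|^2\le\|\nu\|\tag{2.4}$$
*is compact. Here $\mu=\mu(\psi)$ and $\nu=\nu(\psi)$.*

*Proof.* The conditions give $\langle *da,\mu\rangle\le\|\nu\|-r^2\|\mu\|^2$. By (2.1),
$$\|\nabla^a\psi\|^2+2r^2\|\mu\|^2\le C.$$
Thus $|\psi|$ is bounded in $L^2_1$, and $\|\mu\|$ lies between two positive constants. It follows that $r$ and $\|dw\|$ are bounded.

It remains to bound $v$. The 1-form $\langle\nabla^a\psi,i\psi\rangle$ has exterior derivative $|\psi|^2da+O(|\psi|^2+|\nabla^a\psi|^2)$. Integrating against a 1-form $\beta$ gives
$$\Big|\int\langle *da,\beta\rangle|\psi|^2\Big|\le C\|\beta\|_{C^1}.$$
Suppose $\|v_i\|\to\infty$, and take $\beta_i=*dv_i/\|dv_i\|$. Along a subsequence, $\beta_i\to\beta\neq0$ in $V$ and $|\psi_i|\to u\ne0$ in $L^4$. Dividing the inequality by $\|dv_i\|$ yields $\int|\beta|^2u^2=0$.

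So $\beta$ vanishes on a set of positive measure, and hence to infinite order at a density point. Its eigencomponents are polynomials in $*d$ applied to $\beta$, so they also vanish to infinite order there. Strong unique continuation [Ar] gives $\beta=0$, a contradiction.

Thus $v$ is bounded, and elliptic bootstrapping gives compactness. ∎

From now on $V$ is sufficient. By Lemma 2.3, there is $\delta_0\in(0,1]$ such that no solution of (2.4) has both $|\delta|\le\delta_0$ and $\nu=0$.

Fix $R$ so large that all solutions of (2.4) have $\|v\|<R$, and all eigenvalues of $*d$ on $V$ exceed $1/R$ in absolute value. Taking $r=0$ and $w=0$ gives
$$\langle *dv,\nu(\psi)\rangle>\|\nu(\psi)\|\quad\text{if }\|v\|\ge R,\ |\delta|\le1,\ 0\ne\psi\in\ker(D_x-\delta).\tag{2.5}$$

## 3. The perturbation

Let $c(x)=\frac12\langle v,*dv\rangle$.

**Lemma 3.1.** *For almost every $\delta\in(0,\delta_0)$ there is a smooth function $h$ on $M$, equal to $c$ where $\|v\|\ge R$, such that*
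$$\langle\operatorname{grad}h(x),\nu(\psi)\rangle>0\quad\text{whenever }0\ne\psi\in\ker(D_x-\delta).\tag{T}$$

*Proof.* **Choice of $\delta$.** Cover $M$ by countably many open sets, over each of which the eigenspaces in some interval containing $[-2,2]$ form a trivial bundle. There $D_x$ is represented by a smooth Hermitian matrix $A(x)$. By Sard's theorem, almost every $\delta$ is a regular value of all the functions
$$(x,\Phi)\longmapsto\operatorname{tr}(\Phi^*A(x)\Phi),$$
where $\Phi$ ranges over square matrices of unit Hilbert–Schmidt norm. Fix such a $\delta$.

Let $C_x$ be the convex hull of the vectors $\nu(\psi)$, for unit $\psi\in\ker(D_x-\delta)$. Then $0\notin C_x$. Indeed, suppose a convex combination $\sum t_i\nu(\psi_i)$ vanishes. By (2.2), the matrix $\Phi=(\sum t_i\psi_i\psi_i^*)^{1/2}$ gives a critical point with value $\delta$.

**Choice of $h$.** We use duality, in the manner of Sullivan [Su]. Let $\Gamma$ be the compact set of pairs $(x,\psi)$ with $\|v\|\le R$ and $\psi$ a unit vector of $\ker(D_x-\delta)$. By (2.5), it suffices to find $f\in C_c^\infty(\{\|v\|<R\})$ with $d(c+f)(\nu)>0$ on $\Gamma$.

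Suppose there is none. The Hahn–Banach theorem gives a probability measure $m$ on $\Gamma$ such that
$$\int df(\nu)\,dm=0\ \text{ for all such }f,\qquad\int dc(\nu)\,dm\le0.$$
Let $\bar m$ be its projection to $M$, and let $X(x)\in C_x$ be the conditional expectation of $\nu$.

Take a point with $\|v\|<R$ at which the kernel has dimension $k>0$. Nearby, represent $D_x-\delta$ on its small eigenspaces by a $k\times k$ matrix $A_0(x)$. Let $g$ be the real or imaginary part of an entry. Test with $f=\varphi\,\epsilon\arctan(g/\epsilon)$, for $\varphi$ supported in this neighbourhood, and let $\epsilon\to0$. Dominated convergence gives
$$\int_{\{g=0\}}\varphi\,dg(X)\,d\bar m=0.$$
Hence $dA_0(X)=0$ almost everywhere on $\{A_0=0\}$.

On the other hand, at a point of $\{A_0=0\}$, write $X$ as a convex combination $\sum t_i\nu(\psi_i)$. Then
$$\sum t_i\langle dA_0(X)\psi_i,\psi_i\rangle=2\|X\|^2>0.$$
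So $\{A_0=0\}$ has measure zero. Countably many such sets cover the kernel locus in $\{\|v\|<R\}$. Therefore $\bar m$ is concentrated on $\{\|v\|=R\}$. There $dc(\nu)>0$ by (2.5), a contradiction. ∎

Fix $\delta$ and $h$, and write $L=D_x-\delta$. Condition (T) is open, so we may take $h$ to be Morse–Smale. Let $\Lambda$ be the union of its bounded gradient lines. It is a compact subset of the interior of $P$, with index pair $(P,P_-)$ for the downward flow.

We next flatten $c$ near $P$. Let $\chi$ be the convolution of $\max(t,0)$ with an even bump function of integral one that is positive exactly on $(-1,1)$. Then $\chi$ is convex and nondecreasing, and $\chi(t)-\chi(-t)=t$. Choose a smooth compactly supported $\alpha\ge0$ on $V$ with $\|\operatorname{grad}\alpha\|\le1$, and with $\alpha\ge|c|+1$ where $\|v\|\le2R$. Define
$$h_0=\chi(c-\alpha)-\chi(-c-\alpha),\qquad h_\varepsilon=(1-\varepsilon)h_0+\varepsilon h\quad(0\le\varepsilon\le1).$$

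The function $h_\varepsilon-c$ has compact support, and $h_\varepsilon=\varepsilon h$ where $\|v\|\le2R$. Differentiating gives
$$\operatorname{grad}h_\varepsilon=\theta\,(*dv+e),\qquad\varepsilon\le\theta\le1,\quad\|e\|\le1.\tag{3.1}$$
This holds where $\|v\|\ge R$, and everywhere if $\varepsilon=0$. In that case $\theta=\chi'(c-\alpha)+\chi'(-c-\alpha)$.

For $\varepsilon>0$, (3.1) shows that $\|v_-\|$ grows without bound along the downward flow once it reaches $R$. The same holds for $\|v_+\|$ in backward time. So the bounded gradient lines of $h_\varepsilon$ are exactly those in $\Lambda$.

Our perturbed functional is
$$\mathcal L_\varepsilon(a,\Psi)=\tfrac12\langle w,*dw\rangle+h_\varepsilon(x)+\tfrac12\langle(D_a-\delta)\Psi,\Psi\rangle.$$
It differs from the Chern–Simons–Dirac functional by the cylinder function $h_\varepsilon-c$ and by $-\frac\delta2\|\Psi\|^2$. Both are tame [KM, §§11, 37], and we include them in the Banach space of perturbations.

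We use the compactness theorem of [KM, §§10.7, 11.6] in the following form. As the perturbation ranges over a compact set:

- the critical points form a compact set modulo gauge;
- trajectories on a finite cylinder with bounded drop in the functional are precompact modulo gauge on interior domains, in any fixed Sobolev norm.

**Lemma 3.2.** *All critical points of $\mathcal L_0$ are reducible.*

*Proof.* Let $(a,r\psi)$ be a critical point in Coulomb gauge, with $r>0$ and $\|\psi\|=1$. It satisfies the two equations in (2.4), and $r^2\nu=-\theta(*dv+e)$.

If $\theta=0$, then $\nu=0$. Otherwise $\langle *dv+e,\nu\rangle\le-r^2\|\nu\|^2$. In both cases the inequality in (2.4) holds, so $\|v\|<R$. But there $\operatorname{grad}h_0=0$, so $\nu=0$. This contradicts $\delta<\delta_0$. ∎

## 4. Excluding irreducible trajectories

Consider first the linear equations
$$\dot x=-\varepsilon\operatorname{grad}h,\qquad\nabla_t\psi+L\psi=0.\tag{4.1}$$

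**Lemma 4.1.** *For all small $\varepsilon>0$,*
$$\|L_x\psi\|^2+\varepsilon\langle\operatorname{grad}h(x),\nu(\psi)\rangle>0\qquad(x\in P,\ \psi\ne0).\tag{4.2}$$
*Consequently (4.1) has no bounded solution on $\mathbb R$ with $x(t)\in\Lambda$ and $\psi\neq0$.*

*Proof.* Suppose (4.2) fails for unit spinors $\psi_i$ with $\varepsilon_i\to0$. Then $L\psi_i\to0$ and $\langle\operatorname{grad}h,\nu(\psi_i)\rangle\le0$. A subsequential limit contradicts (T).

Along a solution of (4.1), the left side of (4.2) equals $\frac14\frac{d^2}{dt^2}\|\psi\|^2$, by (2.2). A strictly convex function on $\mathbb R$ is unbounded. ∎

**Proposition 4.2.** *For all small $\varepsilon>0$, every downward gradient trajectory on $\mathbb R\times Y$ along which $\mathcal L_\varepsilon$ is bounded has $\Psi=0$.*

*Proof.* We claim that there is no sequence $\varepsilon_i\to0$ with trajectories $(a_i,\Psi_i)$ such that:

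- the total drop in $\mathcal L_{\varepsilon_i}$ tends to zero;
- $\|\Psi_i(t)\|$ attains a positive maximum $r_i$ at $t=0$.

The claim implies the proposition. Applied to constant trajectories, it shows that all critical points are reducible for small $\varepsilon$. The critical values are then $O(\varepsilon)$. By compactness, a trajectory with bounded $\mathcal L_\varepsilon$ approaches the critical set at both ends. Its drop is thus $O(\varepsilon)$, and $\|\Psi\|$ tends to zero at both ends. If $\Psi\neq0$, its norm attains a maximum, and the claim applies again.

To prove the claim, suppose such a sequence exists. In temporal gauge,
$$\dot a=-*dw-\operatorname{grad}h_\varepsilon-\mu(\Psi),\qquad\dot\Psi=-(D_a-\delta)\Psi.$$
Hence
$$\tfrac14\tfrac{d^2}{dt^2}\|\Psi\|^2=\|(D_a-\delta)\Psi\|^2+\langle\operatorname{grad}h_\varepsilon,\nu(\Psi)\rangle+\langle *dw+\mu(\Psi),\mu(\Psi)\rangle.\tag{4.3}$$
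Each term is gauge invariant. We show that the right side is positive at $t=0$ for large $i$, contradicting maximality.

By compactness, the trajectories are bounded modulo gauge on unit time intervals, uniformly in $i$ and in the interval. After gauge transformations, a subsequence converges on compact sets to a constant trajectory of $\mathcal L_0$. By Lemma 3.2, the limit has $\Psi=0$ and $w=0$, so it is a point $x\in M$.

The spinors $\psi_i=\Psi_i/r_i$ solve linear Dirac equations on the cylinder and satisfy $\|\psi_i(t)\|\le1$. Elliptic estimates bound them pointwise, uniformly in $i$ and $t$. They also give $C^1$ convergence on compact sets, along a subsequence, to a bounded solution of $\dot\psi=-L_x\psi$. Such a solution is constant, so $\psi$ is a unit vector of $\ker L_x$.

*The second term of (4.3).* If $\|v_i(0)\|\le R$, this term equals $\varepsilon_ir_i^2\langle\operatorname{grad}h,\nu(\psi_i)\rangle$, which is positive for large $i$ by (T). If $\|v_i(0)\|\ge R$, it is positive for large $i$ by (3.1) and (2.5).

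*The third term.* Let $\Pi_W$ be the orthogonal projection to $W$. The path $w_i$ is a bounded solution of
$$\dot w_i+*dw_i=-r_i^2\,\Pi_W\mu(\psi_i).$$
Since $*d$ is invertible on $W$, the bounded solution is unique. It is given by convolution with a Green's kernel whose operator norm decays exponentially in $|t|$. Dominated convergence gives
$$w_i(0)/r_i^2\longrightarrow-(*d)^{-1}\Pi_W\mu(\psi)\quad\text{in }L^2.$$
Write $\langle *dw_i,\mu(\psi_i)\rangle=\langle w_i,*d\mu(\psi_i)\rangle$. The third term, divided by $r_i^4$, then converges to
$$\|\mu(\psi)\|^2-\|\Pi_W\mu(\psi)\|^2=\|\nu(\psi)\|^2.$$
This is positive by (T), which proves the claim. ∎

Fix such an $\varepsilon$ from now on.

*Proof of Theorem B.* Bounded reducible trajectories of $\mathcal L_\varepsilon$ have $w=0$ and lie in $\Lambda$. As in [KM, §35.1], there is an arbitrarily small further perturbation $\mathfrak q$, vanishing on the reducible locus, that makes the reducible critical points and moduli spaces regular in the blow-up. The complex $\bar C$ is then the coupled Morse complex of (4.1), with $L$ slightly perturbed. That argument is written for $\mathbb T$, and is the same for $M$ because $*d$ is invertible on $W$.

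We check that a small $\mathfrak q$ creates no irreducibles. Otherwise there are $\mathfrak q_i\to0$ and irreducible trajectories of uniformly bounded drop, with $\|\Psi_i\|$ attaining its maximum $r_i$ at $t=0$. As before, we treat critical points first and then trajectories between them.

By Proposition 4.2, a subsequence converges locally to a gradient line in $\Lambda$. The spinor component of $\mathfrak q_i$ vanishes at $\Psi=0$. By tameness it equals $T_i\Psi_i$, where the linear operators $T_i$ tend to zero in the relevant Sobolev norms. So $\Psi_i/r_i$ converges to a nonzero bounded solution of (4.1), contradicting Lemma 4.1. Hence the perturbation is admissible.

A reducible trajectory from an unstable to a stable critical point gives a solution of the perturbed linear equation that decays at both ends. Normalizing at its maximum and letting $\mathfrak q\to0$ gives the same contradiction.

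In the notation of [KM, §22], we have shown that $C^o=0$ and $\partial^u_s=\bar\partial^u_s=0$. Therefore $\check\partial=\bar\partial^s_s$ and $\hat\partial=-\bar\partial^u_u$. All moduli spaces from unstable to stable points are empty, so the $U$ maps likewise reduce to their reducible parts. ∎

## 5. Linear systems

Keep the base flow $\dot x=-\varepsilon\operatorname{grad}h$ fixed. A *linear system* is a Hermitian bundle over $P$ with a unitary connection $\nabla$ and a self-adjoint family $L$. We allow bundles of finite rank. We also allow $\mathcal E$, with its connection and operator altered by smooth families of smoothing operators.

Call a system *quasi-hyperbolic* if $\nabla_t\psi+L\psi=0$ has no nonzero bounded solution over any flow line in $\Lambda$, including the constant ones. This is an open condition, as one sees by normalizing solutions near their supremum and taking a limit.

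We recall the coupled Morse complex $\bar C$ from [KM, §33.3]. It involves only flow lines in the compact set $\Lambda$. After a small perturbation of $L$, it has a generator $(x,j)$ of degree $\operatorname{ind}x+2j$ for each critical point $x$ and each eigenvalue number $j$. The differential counts solutions modulo $\mathbb C^*$ and translation. Signs come from the Morse orientations and the complex orientations of the linear operators. The map $U$ is cap product with the hyperplane class.

For a quasi-hyperbolic system, the generators with negative eigenvalue span a $U$-invariant subcomplex $C^u$. This is because a trajectory from a negative to a positive eigenvalue would decay at both ends. Put $C^s=\bar C/C^u$.

**Lemma 5.1.** *A homotopy through quasi-hyperbolic systems induces an isomorphism of the pairs $(\bar C,C^u)$. It commutes with $U$ up to a chain homotopy preserving $C^u$.*

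*Proof.* Use the continuation map of [KM, §33.3], keeping the base flow fixed and letting the system depend on $t$.

If the homotopy is run slowly enough, no nonzero solution decays at both ends. Otherwise we could centre such solutions at their maxima and obtain, in the limit, a bounded solution of one of the fixed systems. Hence the continuation map and its homotopy for $U$ preserve $C^u$.

Over a constant flow line at $x$, the problem from $(x,j)$ to $(x,j)$ is linear of complex index one, and contributes $+1$. All other contributions lower the Morse index. So the map is unitriangular on both $\bar C$ and $C^u$. ∎

For a quasi-hyperbolic system on a bundle $E$ of finite rank $m$, the zero section over $\Lambda$ is an isolated invariant set of the flow on $E$. Let $I(E)$ be its $S^1$-equivariant Conley index. Number the eigenvalues by $j=0,\dots,m-1$.

**Lemma 5.2.** *For $\dim M<p<2m-1$ there are isomorphisms*
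$$\tilde H_p^{S^1}(I(E))\cong H_p(C^s),\qquad c\tilde H_{p+2}^{S^1}(I(E))\cong H_p(C^u),\qquad\tilde H_p(I(E))\cong H_p(\operatorname{Cone}(U|_{C^s})).$$
*The first two commute with $U$.*

*Proof.* We first construct a metric that is convex along solutions, in the spirit of [Le]. We claim that for some $T$, all nonzero solutions over $\Lambda$ satisfy
$$\|\psi(T)\|^2+\|\psi(-T)\|^2>2\|\psi(0)\|^2.$$
Otherwise take counterexamples with $T_i\to\infty$ and $\|\psi_i(0)\|=1$. If their maxima on $[-T_i,T_i]$ stay bounded, a limit is a nonzero bounded solution. If the maxima tend to infinity, they are attained farther and farther from the endpoints, since growth rates are bounded. Centring and normalizing there again gives a nonzero bounded solution. This proves the claim.

Define a Hermitian metric near $\Lambda$ by
$$N(\psi(0))=\int_{-T}^T(T-|t|)\,\|\psi(t)\|^2dt.$$
Its second derivative along the flow is $N''=\|\psi(T)\|^2+\|\psi(-T)\|^2-2\|\psi(0)\|^2$. This is positive over a neighbourhood of $\Lambda$. Choose an isolating block $K$ for $\Lambda$ in that neighbourhood, with exit set $K_-$ [CE]. Over $K$, put
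$$B=\{N\le1\},\qquad S=\{N=1\},\qquad\tilde Z=\{N=1,\ N'\ge0\},\qquad Z=\tilde Z/S^1.$$
A subscript $-$ denotes restriction to $K_-$. By strict convexity, $B$ is an isolating block and
$$I(E)=B/(\tilde Z\cup B_-)\simeq\operatorname{Cone}(\tilde Z/\tilde Z_-\to K/K_-).\tag{5.1}$$

The complex $\bar C$ is the Morse complex of the induced gradient-like Morse–Smale flow on $\mathbb P(E)$. This flow crosses $\{N'=0\}$ transversely into $Z$. At a rest point with eigenvalue $\lambda$ we have $N'=-2\lambda N$, so $Z$ contains exactly the generators of $C^u$.

The Morse complex of an isolated invariant set is equivalent to the singular complex of an index pair, compatibly with cap products ([Fl]; see also the finite-dimensional discussion in [LM, Chapter 2]). Thus
$$C^u\simeq C_*(Z,Z_-),\qquad C^s\simeq C_*(\mathbb P(E)|_K,\ Z\cup\mathbb P(E)_-).$$

By the Thom isomorphism, $(B,S\cup B_-)$ has no ordinary or Borel homology below degree $2m$. So below degree $2m-1$, the index $I(E)$ has the ordinary and Borel homology of the free pair $(S,\tilde Z\cup S_-)$. This gives the first isomorphism. It also gives the third, since the chain complex of a circle bundle is the cone of cap product with its Euler class.

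Finally, $K/K_-$ has trivial action, so its coBorel homology vanishes above degree $\dim M$. The action on $\tilde Z$ is free. Hence (5.1) gives
$$c\tilde H_{p+2}^{S^1}(I(E))\cong c\tilde H_{p+1}^{S^1}(\tilde Z/\tilde Z_-)\cong H_p(Z,Z_-).\qquad∎$$

## 6. Proof of Theorem A

### The spectrum

We recall the construction of [SS, Chapters 2–3]. Assume the triple cup product vanishes. There is then a smooth invertible self-adjoint family $D'$ over $\mathbb T$ that differs from $D_b$ only on a bounded part of the spectrum. Let $J$ be its sign, let $\phi^\pm$ be the components of $\phi$ in the eigenspaces of $J$, and put
$$\langle\phi,\phi'\rangle_l=\langle|D'|^l\phi,|D'|^l\phi'\rangle.$$
In this section, subscripts on norms denote Sobolev orders. The operators $|D'|^{2l}$ and $J|D'|^{2l}$ are smooth families of pseudodifferential operators of order $2l$. Their derivatives along $\mathbb T$ are therefore bounded as quadratic forms on $L^2_l$, uniformly for $l$ in a bounded interval.

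Spectral sections give smooth finite-rank bundles of smooth spinors $F_n$ over $\mathbb T$. We use only two of their properties:

- $F_n=F_n^+\oplus F_n^-$ is $J$-invariant;
- $F_n$ contains the eigenspinors of $D'$ with eigenvalues in $[-\ell_n,\ell_n]$, where $\ell_n\to\infty$.

Let $\pi_{n,l}$ be the projection to $F_n$ that is orthogonal for $\langle\,,\rangle_l$. Let $W_n$ be finite sums of eigenspaces of $*d$ exhausting $W$, with orthogonal projections $p_n$. Fix an integer $k>5$. On the pullback of $F_n$ to $M\times W_n$, consider the flow
$$\begin{aligned}
\dot x&=-\operatorname{grad}g(x)-\tau\nu(\phi),\\
\dot w&=-*dw-\tau p_n\mu(\phi),\\
0&=\pi_{n,k}\big(\nabla_t\phi+(D_{x+w}-\delta')\phi+\tau i\zeta(\phi)\phi\big).
\end{aligned}\tag{6.1}$$
Here $\zeta(\phi)$ is the Coulomb gauge correction. It is the mean-zero function whose differential is, up to sign, the exact part of $\mu(\phi)$.

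For $(g,\delta',\tau)=(c,0,1)$, this is the flow of [SS] with $k_+=k_-=k$, on the region where their cutoff function equals one. Their term involving $\nabla\pi_{F_n}$ is the component of $\nabla_t\phi$ normal to $F_n$.

Let $A_n$ be the region where $\phi^+$, $\phi^-$ and the positive and negative parts of $v+w$ all have $L^2_k$ norm at most $R'$. For large $R'$ and then large $n$, it is an isolating neighbourhood. Let $I_n$ be its Conley index. By [SS, Chapter 3] and the Thom isomorphism, the homology of $I_n$, shifted down by $2\operatorname{rk}F_n^-+\dim W_n^-$, is independent of large $n$ in each of the four theories. Up to a fixed shift, it is the homology of $\mathbf{SWF}^u$.

Call a smooth local section $\eta$ of $\mathcal E$ over $\mathbb T$ *low* if it takes values in a bounded spectral range of $D'$. For large $n$ we have $|D'|^{-2l}\eta\in F_n$, and so
$$\langle\pi_{n,l}\phi,\eta\rangle=\langle\phi,\eta\rangle\quad\text{for all }\phi.\tag{6.2}$$

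### Step 1: deformation to a linear flow

Deform $(g,\delta',\tau)$ linearly from $(c,0,1)$ to $(h_\varepsilon,\delta,1)$, and then to $(h_\varepsilon,\delta,0)$. The second segment is a rescaling of the spinor, a device also used in [KLS]. By the *full equations* we mean (6.1) with $\pi_{n,k}$ omitted and $p_n$ replaced by $\Pi_W$.

Along the first segment, the full equations are Coulomb projections of gradient flows with tame perturbations. Their critical values are uniformly bounded. By compactness, their bounded solutions are uniformly bounded in $L^2_k$.

Along the second segment, the bounded solutions are exactly the flow lines in $\Lambda$, with $w=0$ and $\phi=0$. For $\tau>0$, apply Proposition 4.2 to $(x,w,\sqrt\tau\,\phi)$. For $\tau=0$, apply Lemma 4.1.

Choose $R'$ strictly larger than all these bounds.

**Lemma 6.1.** *For large $n$, the set $A_n$ is isolating throughout the deformation.*

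*Proof.* We adapt the argument of [Ma] and [SS]. Suppose not. Then there are $n\to\infty$, convergent parameters, and trajectories in $A_n$ touching the boundary at $t=0$. Say $\|\phi_n^+(0)\|_k=R'$. The other three faces are treated identically.

The derivative of $\|\phi_n^+\|_k^2$ vanishes at $t=0$. Pair the third equation of (6.1) with $\phi_n^+\in F_n$ in $\langle\,,\rangle_k$, which removes the projection. Apart from $\nabla_t\phi_n$ and $D'\phi_n$, all terms are bounded in $L^2_k$. Therefore
$$0=-\|\phi_n^+(0)\|_{k+1/2}^2+O(1).$$
So a subsequence of $\phi_n^+(0)$ converges strongly in $L^2_k$.

By (6.2), for large $n$ the trajectories satisfy the full equations when tested against any fixed low section or eigenform. These components are thus equicontinuous in $t$, as are the paths $x_n$. Together with the $L^2_k$ bound, this gives a subsequence converging locally uniformly in $L^2_{k-1}$.

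The limit is a bounded solution of the full equations with $\|\phi^+(0)\|_k=R'$. This contradicts the choice of $R'$. ∎

At $\tau=0$, bounded solutions of (6.1) have $w=0$. We may therefore scale the $w$ in $D_{x+w}$ to zero without changing the invariant set. The resulting flow is the product of $\dot w=-*dw$ and the linear flow
$$\dot x=-\operatorname{grad}h_\varepsilon,\qquad\pi_{n,k}\mathcal D\phi=0,\qquad\text{where }\mathcal D=\nabla_t+L.\tag{6.3}$$

### Step 2: comparison of the linear problems

Put $\iota=2\pi_{n,l}-1$ and
$$\mathcal D_\sigma=(1-\sigma)\mathcal D+\sigma\,\iota\mathcal D\iota,\qquad0\le\sigma\le\tfrac12.$$
Then $\mathcal D_0=\mathcal D$. The operator $\mathcal D_{1/2}$ is block diagonal, and its block on $F_n$ is $\pi_{n,l}\mathcal D$.

**Lemma 6.2.** *For large $n$, all $l\in[0,k]$ and all $\sigma$, the equation $\mathcal D_\sigma\psi=0$ has no nonzero solution bounded in $L^2_l$ over a flow line in $\Lambda$.*

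*Proof.* Since $L-D'$ is bounded on $L^2_l$ over $P$, every smooth path $\phi$ satisfies
$$\langle\mathcal D\phi,J\phi\rangle_l\ge\tfrac12\tfrac d{dt}\langle J\phi,\phi\rangle_l+\|\phi\|_{l+1/2}^2-C\|\phi\|_l^2.$$
The reflection $\iota$ is an $L^2_l$ isometry commuting with $J$. Apply the inequality to $\psi$ and to $\iota\psi$, and take the weighted sum:
$$2\langle\mathcal D_\sigma\psi,J\psi\rangle_l\ge\tfrac d{dt}\langle J\psi,\psi\rangle_l+\|\psi\|_{l+1/2}^2-2C\|\psi\|_l^2.\tag{6.4}$$
The constant is independent of $n$, $l$ and $\sigma$. In particular, no bound on $\nabla\pi_{n,l}$ is needed.

Suppose there are nonzero bounded solutions $\psi_n$ with $n\to\infty$, where $l$ and $\sigma$ may depend on $n$. Scale and translate so that
$$\sup_t\int_t^{t+1}\|\psi_n\|_l^2=1,\qquad\int_0^1\|\psi_n\|_l^2\ge\tfrac12.$$
Every unit interval contains a time at which $\|\psi_n\|_l\le1$. Integrating (6.4) between such times bounds $\int_t^{t+1}\|\psi_n\|_{l+1/2}^2$ uniformly. So the high spectral tails of $\psi_n$ are uniformly small.

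Put $\bar\psi_n=(1-\sigma)\psi_n+\sigma\iota\psi_n$. For a low section $\eta$ and large $n$, (6.2) gives $\langle\bar\psi_n,\eta\rangle=\langle\psi_n,\eta\rangle$ and $\langle\mathcal D\bar\psi_n,\eta\rangle=0$. Hence
$$\tfrac d{dt}\langle\psi_n,\eta\rangle=\langle\bar\psi_n,\nabla_t\eta-L\eta\rangle.\tag{6.5}$$
The right side is bounded in $L^2_{\rm loc}$. Thus, along a subsequence, the flow lines converge and $\psi_n$ converges strongly in $L^2_{\rm loc}(\mathbb R\times Y)$ to some $\psi\ne0$. The sequence $\bar\psi_n$ has the same weak limit.

By (6.5), $\mathcal D\psi=0$. Elliptic estimates show that $\psi$ is bounded, contradicting Lemma 4.1. ∎

By Lemma 6.2, we may deform the projection in (6.3) from $\pi_{n,k}$ to $\pi_{n,0}$ without changing the Conley index. The result is a quasi-hyperbolic system on $F_n$, with connection $\pi_{n,0}\nabla$ and operator $\pi_{n,0}L$. With Step 1, this proves
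$$I_n\simeq\Sigma^{W_n^-}I(F_n).\tag{6.6}$$

### Step 3: comparison of the complexes

Take $l=0$. Then $\mathcal D_\sigma$ is a homotopy of quasi-hyperbolic systems on $\mathcal E$. By Theorem B and Lemma 5.1, the complexes $C^s$ and $C^u$ of $\mathcal D_{1/2}$ compute $\widecheck{HM}$ and $\widehat{HM}$, with their $U$ maps.

Fix a finite window of degrees. We claim that for large $n$ these complexes agree in the window with those of $F_n$, up to the shift $2\operatorname{rk}F_n^-$.

The operator $(1-\sigma)D'+\sigma\iota D'\iota$ has the same spectrum in $[-\ell_n,\ell_n]$ as $D'$. It differs by a uniformly bounded operator from $(1-\sigma)L+\sigma\iota L\iota$. Number eigenvalues so that $j=0$ corresponds to the first positive eigenvalue of $D'$. Then the generators in the window have eigenvalues bounded independently of $n$. For large $n$ they therefore belong to the block $F_n$, where their numbers are $j+\operatorname{rk}F_n^-$.

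Trajectories between these generators lie in Sobolev spaces with exponential weights bounded independently of $n$. On $F_n^\perp$ we have $\|\psi\|_{1/2}^2\ge\ell_n\|\psi\|^2$. Integrate (6.4) and its analogue for the adjoint. For large $n$, this shows that the $F_n^\perp$ block is invertible on those weighted spaces.

So these trajectories lie in $F_n$, and their regularity and complex orientations are the same as in $F_n$. Regularize the system on $F_n$ first. A further sufficiently small perturbation on $\mathcal E$ does not change the finitely many counts in the window, either for the differential or for $U$. This proves the claim.

Both $\operatorname{rk}F_n^+$ and $\operatorname{rk}F_n^-$ tend to infinity, so the shifted window eventually lies in the range of Lemma 5.2. That lemma and (6.6) give the Borel, coBorel and ordinary isomorphisms of Theorem A in any finite window. The shifts are independent of the window, and the first two isomorphisms commute with $U$.

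One sufficiently large window determines each isomorphism completely:

- $\widecheck{HM}$ and Borel homology vanish in low degrees, and $U$ is bijective in high degrees;
- $\widehat{HM}$ and coBorel homology vanish in high degrees, and $U$ is bijective in low degrees;
- $\widetilde{HM}$ and ordinary homology vanish outside a finite range.

Finally, $\overline{HM}$ and Tate homology are obtained from $\widehat{HM}$ and coBorel homology by inverting $U$. This proves Theorem A. ∎

## 7. The explicit formulas

*Proof of Theorem C.* When $b_1=0$, take $F_n=E$. All the projections $\pi_{n,l}$ coincide, and $I_n$ is Manolescu's Conley index. By (6.6), it suffices to compute $I(E)$.

For large $\ell$, inequality (4.2) holds on $E$ with $L$ replaced by its compression to $E$. Indeed, unit counterexamples would be bounded in $L^2_1$, and a weak limit as $\ell\to\infty$ would violate (4.2).

In (5.1) we may therefore take $K=P$ and $N=\|\psi\|^2$. This gives the stated cone with $\{q\le\delta\}$ in place of $\{q\le0\}$, where $q=\langle D_v\psi,\psi\rangle$ is a function on $P$ times the unit sphere of $E$.

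It remains to remove $\delta$. Consider a unit eigenvector of the compression of $D_v$ with eigenvalue in $[0,\delta]$. For large $\ell$ it has $\nu(\psi)\ne0$, and it has $\langle *dv,\nu(\psi)\rangle>0$ if $v\in\partial P$. Both facts follow by the same limiting argument, from $\delta<\delta_0$ and (2.5).

A partition of unity now gives an invariant vector field with two properties. Its $V$-component is $-*dv$ over $\partial P$, and it strictly decreases $q$ on $\{0\le q\le\delta\}$. Collapse everything over $P_-$. The resulting semiflow preserves $\{q\le0\}$ and carries $\{q\le\delta\}$ into it in finite time. So the two cones are equivalent.

If $\mathfrak s$ is spin, take $B_0$ to be the spin connection. Condition (T) is convex and is preserved by $v\mapsto-v$, so we may choose $h$ and $\alpha$ even. The Morse–Smale condition was not used in proving (5.1) or (6.6). Every step is then $\mathrm{Pin}(2)$-equivariant. ∎

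*Proof of Theorem D.* (1) A differential from $(x,j)$ to $(y,j')$ covers a nonconstant flow line, so
$$\operatorname{ind}x-\operatorname{ind}y=1+2(j'-j)\ge1.$$
Thus $j$ filters $C^u$, and the filtration is finite in each degree.

The part of the differential preserving $j$ is the Morse differential, since each isolated flow line carries a regular linear problem of complex index one. At level $j$, the generators of $C^u$ are the critical points in $\{\lambda_j\le\delta\}$. By (T) and (2.2), the flow strictly decreases $\lambda_j$ where $\lambda_j=\delta$. So this level computes the homology of $P\cap\{\lambda_j\le\delta\}$ relative to its intersection with $P_-$.

The functions $\lambda_j$ are continuous and subanalytic, being locally eigenvalues of analytic Hermitian matrices. Only finitely many take values in $[0,1]$ on $P$. For small $\delta$, the pairs above are therefore homotopy equivalent to $(M_j,M_j\cap P_-)$. This identifies $E^1$.

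Higher differentials lower the Morse index by at least three, so they vanish if $\dim M\le2$. The only possible extensions then have quotient $H_2(M_j,M_j\cap P_-)$. This group is free, so they split.

(2) Let $k=\dim_{\mathbb C}\ker D_b$. Choose $\delta$ smaller than the absolute value of every nonzero eigenvalue of $D_b$. Condition (T) is vacuous near $b$, so we may arrange that $b$ is a local minimum of $h$. Let $\gamma$ be the absolute grading of the lowest stable generator over $b$.

With coefficients in $\mathbb Q[H^1(Y;\mathbb Z)]$, the Morse complex of $\mathbb T$ computes the homology of its contractible universal cover. Filtering by Morse index shows that the cycles $(b,j)$ form a basis of $\overline{HM}$. Those of degree less than $\gamma$ are unstable, so they map to zero in $\check C=\bar C/C^u$. Hence $d(Y,\mathfrak s)\ge\gamma$.

Sufficiency is preserved by orientation reversal. The same construction for $-Y$, with the operator $-D_b-\delta$, gives $d(-Y,\mathfrak s)\ge\gamma'$.

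We compute $\gamma'$. Orientation reversal sends a generator of grading $p$ to one of grading $-1-b_1-p$ [KM, §28.3]. The highest unstable generator over $b$ has grading $\gamma-1$ in $\hat C$. On $-Y$ it becomes the lowest stable generator of $-D_b+\delta$ over a local maximum, with grading $-b_1-\gamma$. Replacing the maximum by a minimum lowers this by $b_1$. Replacing $-D_b+\delta$ by $-D_b-\delta$ raises it by $2k$.

Thus $\gamma+\gamma'=2k-2b_1$, which gives the bound. ∎

**Remark.** The number $d+b_1/2$ is the monopole analogue of the twisted correction term of Behrens and Golla [BG]. With their Heegaard Floer value $(-1)^{g+1}/2$ for $S^1\times\Sigma_g$, the right side of D(2) is $2\lfloor(g+1)/2\rfloor$. For a product metric, the Dirac kernels have dimension $2h^0(\mathcal N)$, where $\mathcal N$ is a line bundle of degree $g-1$ [Lin, §4]. So D(2) is a three-dimensional counterpart of Clifford's theorem in that degree.
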